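\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}

\title{Smoothness of the Limiting Spectral Law for Directed\\ Erd\H{o}s--R\'enyi Graphs with Constant Mean Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The adjacency matrix of a directed Erd\H{o}s--R\'enyi graph is the basic model of a sparse non-Hermitian random matrix. When the mean degree $d$ is constant, the circular law fails, and the eigenvalue distribution converges to a measure $\mu_d$ with no known closed form. We determine the Lebesgue decomposition of $\mu_d$ for every $d$. There is never a singular continuous part, and there is an absolutely continuous part exactly when $d>1$. In that case $\mu_d$ is an atom at the origin plus a density that is infinitely differentiable and strictly positive on $0<|z|<\sqrt d$, and that jumps from $(d-1)/(\pi d^2)$ to zero at the edge. We also show that $\mu_d$ is given by the unique non-trivial solution of the unregularized cavity equation. The proof treats the linearized cavity equation as a monotone iterated function system that satisfies the splitting condition of Dubins and Freedman, a condition that Shirokoff and Zaleski also use for stochastic gradient descent.
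\end{abstract}

\noindent\textbf{Key words.} Sparse random matrices, Circular law, Brown measure, Cavity equation, Iterated function systems, Splitting condition

\smallskip
\noindent\textbf{MSC codes.} 60B20, 05C80, 60J05, 60J80

\section{Introduction}

Fix $d>0$, and let $A_n$ be an $n\times n$ matrix with independent Bernoulli$(d/n)$ entries. This is the adjacency matrix of a random directed graph with mean in-degree and out-degree $d$. Sah, Sahasrabudhe and Sawhney \cite{SSS} proved that its eigenvalues $\lambda_1,\dots,\lambda_n$ have a deterministic limiting distribution:
\begin{equation}\label{eq:esd}
\frac1n\sum_{j=1}^n\delta_{\lambda_j}\longrightarrow\mu_d\qquad\text{weakly, in probability.}
\end{equation}
The limit is specified only through its logarithmic potential. That description does not tell us whether the non-zero eigenvalues spread over a two-dimensional region, as they do for dense matrices, or collect on a set of zero area.

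This paper settles the question for all $d$. The main step is a bound on the response of a distributional fixed point equation to a change of $|z|$. We obtain it from the structure of a pair of monotone random maps.

\subsection{Background on Growing Mean Degree}

For dense matrices with i.i.d.\ entries of finite variance, the rescaled spectrum becomes uniform on a disc \cite{TV}; see also the survey \cite{BC}. This circular law persists for sparse matrices whenever the mean degree diverges \cite{RT}.

Densities have also been obtained for several non-uniform limits. For heavy-tailed entries, Bordenave, Caputo and Chafa\"i \cite{BCC} use stable laws to reduce a fixed point equation on a tree to a scalar equation. For matrices with a variance profile, Alt, Erd\H{o}s and Kr\"uger \cite{AEK} invert the linearization of a vector equation in spite of a neutral scaling direction. Our equation has the same neutral direction, but its unknown is a probability law, and neither reduction is available.

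\subsection{Background on Constant Mean Degree}

For \emph{symmetric} matrices, the Lebesgue decomposition of the limit was raised as a problem in \cite{BLS} and \cite[Problem~1]{CS}. Its atoms were studied in \cite{BLS,Salez}, its continuous part in \cite{BSV}, and its absolutely continuous part for large $d$ in \cite{AB}. These works rest on the spectral theory of self-adjoint operators and give no regularity for $\mu_d$.

For \emph{directed} graphs, the cavity equations of Rogers and P\'erez Castillo \cite{RPC} are widely used to compute a spectral density numerically, and their expansion about the trivial solution is used to locate its edge \cite{MNR}. On the rigorous side, $\mu_d$ is the Brown measure of an operator on a Galton--Watson tree \cite{SSS,CZ}. The edge at radius $\sqrt d$ is the subject of recent work of Coste and Zhu \cite{CZ}. We claim no novelty for the location of the edge, or for the rotation invariance of $\mu_d$, although both appear in our proof.

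To our knowledge, there was no $d>1$ for which $\mu_d$ was known to have an absolutely continuous part, or to have no singular continuous part. The randomness in $A_n$ is discrete, so there is no entry density over which to average.

\subsection{Background on Monotone Iterated Function Systems}

An iterated function system (IFS) composes independent random maps. Two monotone maps $g,h$ of an interval $I$ satisfy the \emph{splitting condition} of Dubins and Freedman \cite{DF} (see also \cite{BhL}) if
\begin{equation}\label{eq:DF}
h(I)\le y_0\le g(I)\qquad\text{for some }y_0\in I.
\end{equation}
A set lying on one side of $y_0$ can then be reached by only one of the maps. This yields geometric estimates without contraction and without smooth noise. Shirokoff and Zaleski \cite{SZ} analyze stochastic gradient descent in this way. They use monotonicity to separate a uniformly transient set from the rest of the state space, and splitting to obtain geometric convergence.

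We share this monotone viewpoint with \cite{SZ}. The linearized cavity equation is generated by an increasing map and a decreasing map of $(0,\infty)$, and these satisfy \eqref{eq:DF}. Because the tree branches, the maps occur with total intensity $2d$, so the theorem of \cite{DF} does not apply as it stands. Splitting nevertheless lowers the rate at each end of $(0,\infty)$ to nearly $dq<1$, where $q$ is an extinction probability. Both ends are therefore uniformly transient. On the compact interval that remains, we use a conservation law.

\subsection{Contributions and Organization}

For every $d>1$ we prove the following:
\begin{itemize}
\item Away from the origin, $\mu_d$ is absolutely continuous.
\item Its density is smooth and strictly positive on the whole punctured disc, so the spectrum has no annular gaps.
\item The unregularized cavity equation has one non-trivial solution, and this solution gives $\mu_d$.
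\item The density has an explicit positive limit at the edge.
\end{itemize}
Section~\ref{sec:main} states the result and \S\ref{sec:ex} compares it with two solvable examples. Section~\ref{sec:bg} sets up the tree recursion, and \S\ref{sec:ifs} writes its linearization as an IFS. The uniform estimates are in \S\ref{sec:lemmas}, and the proof is completed in \S\ref{sec:proof}.

\section{Main Result}\label{sec:main}

\subsection{Problem Setting}

Except in Corollary~\ref{cor}, we assume $d>1$. Let $q\in(0,1)$ be the extinction probability of a Poisson$(d)$ branching process. The equation $y=e^{-d(1-y)}$ has exactly two roots in $[0,1]$, namely $q$ and $1$, and
\begin{equation}\label{eq:dq}
dq<1 .
\end{equation}
We write $t=|z|^2$ and define the radial distribution function
\[
F(t):=\mu_d\{z\in\mathbb C:|z|^2\le t\}.
\]
For $t>0$ and $\eta\ge0$, the \emph{cavity equation} for a random variable $u\in[0,\infty)$ is
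\begin{equation}\label{eq:cav}
u\overset{\rm law}{=}\frac{U}{t+UV},\qquad U=\eta+\sum_{j=1}^{N}u_j,\qquad V=\eta+\sum_{k=1}^{N'}v_k .
\end{equation}
Here $N,N'$ are Poisson$(d)$, the $u_j$ and $v_k$ are copies of $u$, and all of these are independent. When $\eta=0$, we call $u=0$ the trivial solution.

\subsection{Statement of the Main Result}

\begin{theorem}[Main result]\label{thm}
Let $d>1$.
\begin{enumerate}[label=(\alph*)]
\item There are a constant $a_d$ and a strictly positive function $\rho_d\in C^\infty(0,\sqrt d)$ such that
\[
\mu_d=a_d\,\delta_0+\rho_d(|z|)\,\one_{\{0<|z|<\sqrt d\}}\dd z ,
\]
where $\mathrm dz$ is area measure on $\mathbb C$.
\item For $0<t<d$ and $\eta=0$, equation \eqref{eq:cav} has exactly one non-trivial solution in law. For this solution,
\[
F(t)=\E\,\frac{t}{t+UV}.
\]
Moreover, $1-(1-q)^2\le a_d<1$.
\item The limit of the density at the edge is
\[
\rho_d(\sqrt d\,-)=\frac{d-1}{\pi d^2}.
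\]
\end{enumerate}
\end{theorem}

\begin{corollary}[Lebesgue decomposition]\label{cor}
For every $d>0$, the measure $\mu_d$ has no singular continuous part. It has a non-zero absolutely continuous part if and only if $d>1$.
\end{corollary}

We add three comments.
\begin{itemize}
\item The theorem is not perturbative. It holds all the way down to the percolation threshold.
\item Since $\rho_d(\sqrt t)=F'(t)/\pi$ and $a_d=F(0+)$, part (b) determines $\mu_d$ with no limit in $n$ or $\eta$.
\item The density is integrable, but we make no claim that it stays bounded at the origin.
\end{itemize}

\section{Two Examples}\label{sec:ex}

These examples are illustrations and are not used in the proofs.

\subsection{The Mean-Field Approximation}

Replace $U$ and $V$ in \eqref{eq:cav} by their means and set $\eta=0$. The non-trivial solution is then $U=V=\sqrt{d-t}$, which gives $F(t)=t/d$. This is the circular law, with density $1/(\pi d)$. By Theorem~\ref{thm}, the approximation predicts the correct support. However, it misses the atom, and it overestimates the density at the edge by the factor $d/(d-1)$.

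\subsection{A Singular Limit without Splitting}

A directed cycle of length $n$ is also locally a tree. Its limiting spectral law is uniform on the unit circle, so it is rotation invariant and singular continuous. Its cavity recursion has $N=1$ and $N'=0$, and at $\eta=0$ it iterates the bijection $y\mapsto y/t$ of $(0,\infty)$. No splitting occurs.

For $d$ near $1$, the giant strongly connected component of $A_n$ consists mostly of long unbranched paths. Theorem~\ref{thm} shows that their occasional branching is enough to make the density smooth across $|z|=1$.

\section{Mathematical Background}\label{sec:bg}

Throughout, $s=\log t$, and a dot denotes $\partial/\partial s$ at fixed $\eta$.

\subsection{The Limiting Tree}

Define a random weighted tree $T$ recursively. Its root $o$ is joined to a partner $o'$ by an edge of weight $\sqrt t$. Independent copies $T_1,\dots,T_N$ of $T$ are attached to $o'$, and independent copies $T'_1,\dots,T'_{N'}$ are attached to $o$. Each copy is attached at its root by an edge of weight $1$. Let $H$ be the weighted adjacency operator of $T$.

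This tree is the local weak limit of the graph of
\[
H_n=\begin{pmatrix}0&A_n-z\\(A_n-z)^*&0\end{pmatrix},\qquad |z|^2=t .
\]
The vertices $o$ and $o'$ correspond to a row and the column with the same index. On a tree, the phases of the weights can be removed by a diagonal unitary conjugation.

By unimodularity, $H$ is almost surely essentially self-adjoint \cite[\S3]{Bor}. Consequently the resolvent entries of $H_n$ near a uniform root converge in law to those of $H$, up to these phases \cite{BL}. Let $\sigma_t$ be the expected spectral measure of $H$ at $o$. We use the following result.

\begin{theorem}[{\cite[Theorem 1.1]{SSS}, \cite[Lemma 9]{CZ}}]\label{thm:SSS}
The limit $\mu_d$ in \eqref{eq:esd} exists and is the Brown measure of the adjacency operator of the directed Poisson--Galton--Watson tree. That is, for $z\neq0$,
\[
\int\log|z-\lambda|\dd\mu_d(\lambda)=\int\log|y|\dd\sigma_{|z|^2}(y).
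\]
\end{theorem}

The potential is radial, so $\mu_d$ is rotation invariant. For $\eta>0$, set
\[
G=(H-i\eta)^{-1},\qquad u=u(T)=-iG_{oo}.
\]
Since $T$ is bipartite, its spectral measure at $o$ is symmetric, and so $u\in(0,1/\eta]$. Put $u_j=u(T_j)$ and $v_k=u(T_k')$, define $U,V$ by \eqref{eq:cav}, and let
\[
x:=\frac{t}{t+UV},\qquad F_\eta(t):=\E x .
\]

\begin{proposition}[Cavity representation]\label{prop:cav}
Let $\eta>0$.
\begin{enumerate}[label=(\alph*)]
\item Almost surely, $u=U/(t+UV)$.
\item Each derivative $\partial_s^r\log u$, $r\ge1$, is bounded by a deterministic constant, locally uniformly in $t$. The constant may depend on $\eta$.
\item For $0<t_1<t_2$, we have $\int_{t_1}^{t_2}F_\eta\dd t/t\to\int_{t_1}^{t_2}F\dd t/t$ as $\eta\to0$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) By the Schur complement formula, the block of $G$ on $\{o,o'\}$ is the inverse of
\[
\begin{pmatrix}-iV&\sqrt t\\ \sqrt t&-iU\end{pmatrix}.
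\]
This gives (a), and also $\sqrt t\,G_{oo'}=x$.

(b) The operator $H$ is affine in $\sqrt t$, with a coefficient of norm $1$. Also $\|G\|\le1/\eta$ and $\|G\delta_o\|^2=\|G^*\delta_o\|^2=u/\eta$. Hence the $r$th derivative of $u$ in $\sqrt t$ has modulus at most $r!\,\eta^{-r}u$.

(c) Take $z=\sqrt t$ and differentiate $n^{-1}\E\log|\det(H_n-i\eta)|$ in $s$. The derivative is $-\sqrt t$ times the mean resolvent entry between a row and its column. It is bounded by $\sqrt t/\eta$ and converges to $\E x$. The expected spectral measures of $H_n$ have bounded second moments, so the function itself converges to
\[
L_\eta(t):=\int\log(y^2+\eta^2)\dd\sigma_t(y).
\]
Thus $L_\eta(t_2)-L_\eta(t_1)=\int_{t_1}^{t_2}F_\eta\dd t/t$. By monotone convergence, Theorem~\ref{thm:SSS} and averaging over $|z|^2=t$,
\[
L_\eta(t)\to\int\log\max(t,|\lambda|^2)\dd\mu_d(\lambda)\qquad(\eta\to0).
\]
The increment of the right side from $t_1$ to $t_2$ is $\int_{t_1}^{t_2}F\dd t/t$.
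\end{proof}

\subsection{Edge Probabilities and Symmetries}

The identity $1/u=\eta+t/U+\sum_kv_k$ defines a probability vector $p$ with entries
\[
p_0=\eta u,\qquad p_*=tu/U=x,\qquad p_k=uv_k=(1-x)v_k/V\quad(1\le k\le N').
\]
Let $\hat T_k$ be $T$ with $T'_k$ deleted, and put $\hat v_k=u(\hat T_k)$. Then $1/u=v_k+1/\hat v_k$, and therefore
\begin{equation}\label{eq:p}
p_k=\frac{v_k\hat v_k}{1+v_k\hat v_k},\qquad p_k(1-p_k)=u^2\frac{v_k}{\hat v_k},\qquad x(1-x)=tu^2\frac VU .
\end{equation}
We use two symmetries repeatedly.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} Exchanging $o$ and $o'$ preserves the law of $T$. It exchanges $U$ and $V$ and fixes $x$.
\item\label{S2} Since $N'$ is Poisson, Mecke's formula gives $\E\sum_kf(T'_k,\hat T_k)=d\,\E f(T',T)$, where $T'$ is an independent copy of $T$. In particular, integrable antisymmetric functions $f$ contribute zero. The same formula holds for the trees attached to $o'$.
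\end{enumerate}

\subsection{Two Elementary Facts}

Let $p$ be a probability vector with entries in $(0,1)$, and let $\sum_e\xi_e=0$. Define
\[
Q(p,\xi):=\sum_e\xi_e^2\Big(\frac1{p_e}-\frac1{1-p_e}\Big).
\]
The inequality $Q\ge0$ is the concavity of the Bethe entropy, due to Vontobel \cite{Von}. We need it in the form
\begin{equation}\label{eq:Q}
Q(p,\xi)=\sum_e\frac{p_e}{1-p_e}\sum_{\{f,f'\}\not\ni e}p_fp_{f'}\,(b_f-b_{f'})^2,\qquad b_e:=\xi_e/p_e ,
\end{equation}
where the inner sum is over unordered pairs. To check \eqref{eq:Q}, note that the inner sum equals $(1-p_e)\sum_fp_fb_f^2-p_eb_e^2$. If $p$ has at least three entries, \eqref{eq:Q} shows that $Q(p,\xi)>0$ for $\xi\ne0$.

Next, let $Y_1,Y_2,Y_3$ be i.i.d. Since $2Y_1=(Y_1+Y_2)+(Y_1+Y_3)-(Y_2+Y_3)$,
\begin{equation}\label{eq:iid}
2\|Y_1\|_\ell\le3\|Y_1+Y_2\|_\ell\qquad(\ell\ge1).
\end{equation}

\section{The Linearized Equation as a Monotone Iterated Function System}\label{sec:ifs}

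Fix $t,\eta>0$. For a bounded measurable function $\psi$ of the tree, let
\[
\alpha_\psi=\frac1U\sum_ju_j\psi(T_j),\qquad \beta_\psi=\frac1V\sum_kv_k\psi(T_k'),
\]
and define
\[
\cK\psi=x\alpha_\psi-(1-x)\beta_\psi,\qquad \cP\psi=x\alpha_\psi+(1-x)\beta_\psi .
\]
The operator $\cP$ is positive, and $\cP1\le1$. Differentiating $1/u=V+t/U$ shows that $\phi:=\dot u/u$ solves
\begin{equation}\label{eq:lin}
\phi-\cK\phi=-x .
\end{equation}
Our task is to invert $1-\cK$ uniformly as $\eta\to0$. The absolute values of the coefficients of $\cK$ sum to nearly $1$ when $U$ and $V$ are of order one, so a Neumann series gives no uniform bound.

Attaching one more subtree, with value $y$, to $o'$ or to $o$ changes $u$ to
\[
g(y)=\frac{U+y}{t+(U+y)V}\qquad\text{or}\qquad h(y)=\frac{U}{t+U(V+y)},
\]
respectively. The random map $g$ is increasing, $h$ is decreasing, and $g(0)=h(0)=u$. They therefore satisfy the splitting condition at the random point $u$:
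\begin{equation}\label{eq:split}
h\big((0,\infty)\big)\le u\le g\big((0,\infty)\big)\le 1/V .
\end{equation}
The absolute values of their derivatives in logarithmic coordinates are
\[
Dg(y)=\frac{ty}{(U+y)(t+(U+y)V)}\le1,\qquad Dh(y)=y\,h(y)\le1 .
\]
By \ref{S2}, every bounded measurable $W:(0,\infty)\to\mathbb R$ satisfies
\begin{equation}\label{eq:dual}
\E[W(u)\,\cP\psi]=\E[\cP^\star W(u)\,\psi],
\end{equation}
where
\[
\cP^\star W(y):=d\,\E\big[W(g(y))Dg(y)+W(h(y))Dh(y)\big].
\]
Thus $\cP$ is dual to a weighted IFS generated by $g$ and $h$.

\section{Lemmas for the Cavity Equation}\label{sec:lemmas}

\subsection{Properties of the Solutions as $\eta\to0$}

\begin{lemma}[Moments]\label{lem:mom}
Let $t\ge t_0>\sqrt d$, $\eta>0$ and $m=\E U$. Then $\E U^r\le C_rm^r$ for all $r\in\mathbb N$, and $\PP(U>m/2)\ge c>0$. The constants do not depend on $t$ or $\eta$.
\end{lemma}

\begin{proof}
All moments of $U$ are finite, and its cumulants are non-negative. Since $u\le U/t$, the cumulant of order $r\ge2$ is $d\,\E u^r\le dt_0^{-2}\,\E U^r$. The moment $\E U^r$ is this cumulant plus a sum of products of lower cumulants of total order $r$. As $dt_0^{-2}<1$, the first claim follows by induction. The second is the Paley--Zygmund inequality.
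\end{proof}

\begin{lemma}[Compactness]\label{lem:tight}
Let $(t_n,\eta_n)\to(t,0)$, with $t>0$ and $\eta_n>0$. The corresponding laws of $u$ are tight on $[0,\infty)$, and every limit point solves \eqref{eq:cav} with $\eta=0$. If $t<d$, every limit point has $\PP(u=0)=\PP(U=0)=q$. If $t\ge d$, the limit is trivial.
\end{lemma}

\begin{proof}
Step 1: Tightness. Let $0<\eta\le1$. All logarithms below are integrable, because $\eta\le1/u\le\eta+(t+N')/\eta$. By \eqref{eq:p}, \ref{S1} and \ref{S2},
\begin{align*}
\E\Big[x\log\big(x(1-x)\big)+\sum_kp_k\log\big(p_k(1-p_k)\big)\Big]&=\E\big[2(1-\eta u)\log u+x\log t\big],\\
\E\log\big(x(1-x)\big)&=2\,\E\log u+\log t .
\end{align*}
Subtracting, and using $y\log y\ge-1/e$, we obtain
\[
\E\Big[\sum_kp_k\log\big(p_k(1-p_k)\big)-(1-x)\log\big(x(1-x)\big)\Big]\le1+|\log t| .
\]
We have $\E\sum_kp_k\log p_k\ge-d$, $\;-(1-x)\log(1-x)\ge0$, and $\sum_kp_k\le1-x$. Since $(1-p_k)/x=1+U(V-v_k)/t$, it follows that
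\begin{equation}\label{eq:log}
\E\sum_kp_k\log\Big(1+\frac{U(V-v_k)}t\Big)\le1+d+|\log t| .
\end{equation}
Every term in the sum is non-negative. Let $M\ge\max(1,\sqrt t)$, and restrict to the event that $N=1$, $N'=2$ and $u_1,v_1,v_2>M$. There $p_1+p_2\ge1/4$. So \eqref{eq:log} gives
\[
\PP(u>M)^3\log(1+M^2/t)\le C(1+|\log t|),
\]
with $C$ depending only on $d$. This proves tightness. Limit points solve \eqref{eq:cav} by continuity. For any solution with $\eta=0$,
\begin{equation}\label{eq:zero}
\PP(u=0)=\PP(U=0)=e^{-d\,\PP(u>0)},\qquad\text{so}\qquad\PP(u=0)\in\{q,1\}.
\end{equation}

Step 2: The case $t<d$. For $\eta>0$ we have
\[
\frac u{1+u}=\frac U{t+U(1+V)}\ge\frac1{\max(t,1)}\cdot\frac U{1+U}\cdot\frac1{1+V}.
\]
Mecke's formula and the inequality $1+y+U\le(1+y)(1+U)$ give
\[
\E\frac U{1+U}\ge d\;\E\frac u{1+u}\;\E\frac1{1+U}.
\]
Combine these and divide by $\E[u/(1+u)]>0$. The result is
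\begin{equation}\label{eq:nontriv}
\Big(\E\frac1{1+U}\Big)^2\le\frac{\max(t,1)}d .
\end{equation}
For $t<d$ this excludes the trivial limit, and \eqref{eq:zero} gives the claim.

Step 3: The case $t\ge d$. Tightness and Lemma~\ref{lem:mom} keep $\E U$ bounded along the sequence. Hence every limit point has finite mean. A non-trivial one would satisfy $\E u<\E U/t=(d/t)\,\E u$, which is impossible.
\end{proof}

\subsection{Uniform Transience of the Two Ends}

For $M>1$, decompose the state space of the IFS as
\[
(0,\infty)=B_-\cup J\cup B_+,\qquad B_-=(0,1/M),\quad J=[1/M,M],\quad B_+=(M,\infty).
\]
The next proposition implies that the total weight of trajectories that stay in $B_-\cup B_+$ decays geometrically. This is where splitting is used.

\begin{proposition}[Uniform transience]\label{prop:trans}
Let $K\subset(0,d)$ be compact. There are $\gamma<1$, $\Lambda\ge1$, $M>1$ and $\eta_0\in(0,1]$ such that the following holds for $t\in K$ and $0<\eta\le\eta_0$. We have $\PP(u\in J)\ge(1-q)/2$, and the function $W=\one_{B_-}+\Lambda\one_{B_+}$ satisfies
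\[
\cP^\star W\le\gamma W+2d\Lambda\,\one_J .
\]
\end{proposition}

\begin{proof}
By \eqref{eq:dq} we can choose $\gamma\in(dq,1)$, then $\Lambda$ large, and then $0<\delta\le(1-q)/4$ small, so that
\[
d(q+2\delta+2/\Lambda)\le\gamma,\qquad d(q+2\delta+2\Lambda\delta)\le\gamma .
\]
There are $M\ge\delta^{-1/2}$ and $\eta_0$ such that, for $t\in K$ and $\eta\le\eta_0$,
\begin{equation}\label{eq:M}
\PP(u<1/M)\le q+\delta,\qquad\PP(V<1/M)\le q+\delta,\qquad\PP(U+1>tM)\le\delta .
\end{equation}
Indeed, a failure along a sequence with $M\to\infty$ and $\eta\to0$ would contradict Lemma~\ref{lem:tight}. Since $u\le U/t$, we also have $\PP(u>M)\le\delta$. The bound on $\PP(u\in J)$ follows.

By the splitting condition \eqref{eq:split}, for \emph{every} $y>0$,
\begin{align*}
\PP(g(y)\in B_-)&\le\PP(u<1/M)\le q+\delta,\\
\PP(g(y)\in B_+)&\le\PP(V<1/M)\le q+\delta,\\
\PP(h(y)\in B_+)&\le\PP(u>M)\le\delta .
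\end{align*}
For $y\in B_+$, these bounds give $\cP^\star W(y)\le d[\Lambda(q+2\delta)+2]\le\gamma\Lambda$.

Now let $y\in B_-$. Then $g(y)\le(U+1)/t$, so $\PP(g(y)\in B_+)\le\delta$. If $h(y)\in B_-$, then $Dh(y)\le M^{-2}\le\delta$. Hence $\cP^\star W(y)\le d[q+2\delta+2\Lambda\delta]\le\gamma$.

For $y\in J$, the bound $2d\Lambda$ follows from $Dg,Dh\le1$.
\end{proof}

\subsection{Inverting the Linearized Equation}

Define the weight
\[
w(y):=\E\,\frac{yu}{(1+yu)^2}\le1 .
\]

\begin{lemma}[Conservation law]\label{lem:cons}
For bounded $\psi\ge0$, we have $\E[w(u)\cP\psi]\le\E[w(u)\psi]$.
\end{lemma}

\begin{proof}
Write $\psi_k'=\psi(T_k')$. Deleting $T'_k$ divides the remaining entries of $p$ by $1-p_k$. By \eqref{eq:p} and \ref{S2},
\begin{align*}
d\,\E[w(u)\cP\psi]&=\E\sum_kp_k(1-p_k)\,\cP\psi(\hat T_k)
=\E\sum_kp_k\Big(x\alpha_\psi+\sum_{k'\ne k}p_{k'}\psi'_{k'}\Big)\\
&\le\E[x(1-x)\alpha_\psi]+\E\sum_kp_k(1-x-p_k)\psi_k' .
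\end{align*}
By \ref{S1}, the first term equals $\E[x(1-x)\beta_\psi]=\E[x\sum_kp_k\psi_k']$. The right side is therefore $\E\sum_kp_k(1-p_k)\psi_k'$, which equals $d\,\E[w(u)\psi]$ by \ref{S2}.
\end{proof}

\begin{proposition}[Uniform inverse bound]\label{prop:inv}
Let $K$ and $\eta_0$ be as in Proposition~\ref{prop:trans}, and let $\ell\ge2$ be even. There is $C=C(d,K,\ell)$ such that
\[
\|\psi\|_\ell\le C\,\|\psi-\cK\psi\|_\ell
\]
for all $t\in K$, all $0<\eta\le\eta_0$ and all bounded measurable $\psi$.
\end{proposition}

\begin{proof}
Put $S=\psi-\cK\psi$. The constants $c,C>0$ depend only on $d,K,\ell$ and may change from line to line.

Step 1: The compact interval. By Jensen's inequality,
\[
\Delta:=\cP(\psi^\ell)-(\cK\psi)^\ell\ge0 .
\]
Lemma~\ref{lem:cons} and convexity give
\begin{equation}\label{eq:gap}
\E[w(u)\Delta]\le\E\big[w(u)\big(\psi^\ell-(\psi-S)^\ell\big)\big]\le\ell\,\|\psi\|_\ell^{\ell-1}\|S\|_\ell .
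\end{equation}
Consider the event
\begin{equation}\label{eq:E}
\mathcal E=\{N=N'=1,\ u_1\in J,\ v_1\in J\},
\end{equation}
which has probability at least $c$. On $\mathcal E$, the value $u$ lies in a fixed compact subset of $(0,\infty)$. Since $\PP(u\in J)\ge c$, we have $w(u)\ge c$ there.

On $\mathcal E$, the quantity $\cK\psi$ is a convex combination of $y_1=\psi(T_1)$, $y_2=-\psi(T_1')$ and $0$, in which $y_1$ and $y_2$ each have mass at least $c$. Move mass $c$ from each of them to their midpoint, and then apply Jensen's inequality. This gives
\[
\Delta\ge c\Big[y_1^\ell+y_2^\ell-2\Big(\frac{y_1+y_2}2\Big)^\ell\Big]\ge2c\Big(\frac{\psi(T_1)+\psi(T_1')}2\Big)^\ell ,
\]
where the last step is the binomial theorem. Given $\mathcal E$, the trees $T_1$ and $T_1'$ are independent copies of $T$ conditioned on $u\in J$. So \eqref{eq:iid} and \eqref{eq:gap} yield
\begin{equation}\label{eq:core}
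\E[\psi^\ell;\,u\in J]\le C\|\psi\|_\ell^{\ell-1}\|S\|_\ell .
\end{equation}

Step 2: The two ends. Choose $\varepsilon>0$ with $(1+\varepsilon)\gamma<1$. Since $\Delta\ge0$,
\[
\psi^\ell=(\cK\psi+S)^\ell\le(1+\varepsilon)\cP(\psi^\ell)+CS^\ell .
\]
Multiply by $W(u)$ and use \eqref{eq:dual} and Proposition~\ref{prop:trans}:
\[
\E[W(u)\psi^\ell]\le(1+\varepsilon)\gamma\,\E[W(u)\psi^\ell]+C\,\E[\psi^\ell;\,u\in J]+C\|S\|_\ell^\ell .
\]
The first term on the right is finite and can be absorbed on the left. Since $W\ge1$ outside $J$, \eqref{eq:core} now gives
\[
\|\psi\|_\ell^\ell\le C\|\psi\|_\ell^{\ell-1}\|S\|_\ell+C\|S\|_\ell^\ell .
\]
The claim follows from Young's inequality.
\end{proof}

\section{Proof of the Main Result}\label{sec:proof}

\subsection{Proof of Part (a)}

\emph{Step 1: $F$ is smooth on $(0,d)$.} Fix a compact interval $K\subset(0,d)$, and put $\phi_r=\partial_s^r\log u$. We show by induction on $r\ge1$ that all moments of $\phi_r$ are bounded, uniformly in $t\in K$ and $\eta\le\eta_0$.

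For a function of the form $f=\log\sum_e\exp(f_e)$, the chain rule gives
\begin{equation}\label{eq:chain}
\Big|f^{(r)}-\sum_e\exp(f_e-f)\,f_e^{(r)}\Big|\le C_r\Big(1+\max_e\max_{1\le i<r}|f_e^{(i)}|\Big)^r .
\end{equation}
The constant does not depend on the number of terms, since the remainder is a polynomial in averages with respect to the probability weights $\exp(f_e-f)$. Apply \eqref{eq:chain} first to $\log U$, and then to $-\log u=\log(\eta+\sum_kv_k+e^{s}/U)$. We find that $|\phi_r-\cK\phi_r|$ is at most a fixed polynomial in
\[
Z_r:=\max\big\{|\phi_i(T_j)|,\ |\phi_i(T_k')|\;:\;1\le i<r,\ j\le N,\ k\le N'\big\},
\]
where an empty maximum is $0$. We have $\E Z_r^\ell\le2d\sum_{i<r}\E|\phi_i|^\ell$, which is bounded by the induction hypothesis. By Proposition~\ref{prop:cav}(b), each $\phi_r$ is a bounded function, so Proposition~\ref{prop:inv} applies and completes the induction.

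By \eqref{eq:chain}, the derivatives of $\log U$ also have bounded moments. Since $x=\exp(s+\log u-\log U)\le1$, all derivatives of $F_\eta$ are bounded on $K$, uniformly in $\eta\le\eta_0$. By the Arzel\`a--Ascoli theorem and Proposition~\ref{prop:cav}(c), every limit point of $F_\eta$ is smooth and equals $F$ almost everywhere. As $F$ is monotone, they agree everywhere in the interior of $K$. Hence $F\in C^\infty(0,d)$, and
\begin{equation}\label{eq:conv}
F_\eta\to F\quad\text{with all derivatives, locally uniformly on }(0,d).
\end{equation}

\medskip\noindent
\emph{Step 2: There is no mass on or outside the edge.} Take $t_n\uparrow d$. By \eqref{eq:conv}, we can choose $\eta_n\to0$ with $F_{\eta_n}(t_n)-F(t_n)\to0$. By Lemma~\ref{lem:tight}, $U$ and $V$ tend to $0$ in probability, so $F_{\eta_n}(t_n)\to1$. Thus $F(d-)=1$. Rotation invariance now gives the decomposition in (a), with
\[
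a_d=F(0+),\qquad\rho_d(\sqrt t)=F'(t)/\pi .
\]

\medskip\noindent
\emph{Step 3: An energy inequality.} Write $\alpha=\dot U/U=\alpha_\phi$ and $\beta=\dot V/V=\beta_\phi$. The entries of $p$ are proportional to $\eta$, $t/U$ and $v_k$, whose logarithmic derivatives are
\[
a_0=0,\qquad a_*=1-\alpha,\qquad a_k=\phi(T_k') .
\]
Therefore $\dot p_e/p_e=a_e-\sum_fp_fa_f$ and $\sum_e\dot p_ea_e=\sum_e\dot p_e^2/p_e$.

Let $\theta_e=\dot p_e/(p_e(1-p_e))$. By \eqref{eq:p} and the definition of $x$,
\[
\theta_k=\phi(T_k')+\phi(\hat T_k),\qquad\theta_*=1-\alpha-\beta .
\]
The symmetries \ref{S2} and \ref{S1} give, respectively,
\[
\E\sum_k\dot p_k\theta_k=2\,\E\sum_k\dot p_ka_k,\qquad\E[\dot x\,\theta_*]=2\,\E[\dot x\,a_*]-\dot F_\eta .
\]
Add these identities and use $\dot p_0\theta_0\ge0$ to obtain
\begin{equation}\label{eq:energy}
\dot F_\eta=\E\Big[2\sum_e\frac{\dot p_e^2}{p_e}-\sum_{e\ne0}\frac{\dot p_e^2}{p_e(1-p_e)}\Big]\ge\E\,Q(p,\dot p).
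\end{equation}

\medskip\noindent
\emph{Step 4: The density is positive.} Suppose that $F'(t)=0$ for some $t\in(0,d)$. By \eqref{eq:conv} and \eqref{eq:energy}, $\E Q(p,\dot p)\to0$ as $\eta\to0$.

Let $J=[1/M,M]$, where $M$ is any constant at least as large as in Proposition~\ref{prop:trans}. On the event that $N=1$, $N'=2$ and $u_1,v_1,v_2\in J$, keep only the term $e=2$, $\{f,f'\}=\{1,*\}$ of \eqref{eq:Q}. This gives
\[
Q(p,\dot p)\ge c\,\big(\phi(T_1')+\alpha-1\big)^2,
\]
with $c>0$ independent of $\eta$. On this event $|\alpha-\phi(T_1)|\le\eta M|\phi(T_1)|$, which tends to $0$ in $L^2$ by Step~1. Applying \eqref{eq:iid} to $\phi-\frac12$, conditioned on $u\in J$, we get
\begin{equation}\label{eq:half}
\E\big[(\phi-\tfrac12)^2;\ 1/M\le u\le M\big]\to0\qquad\text{for every large }M .
\end{equation}

Now consider the event $\mathcal E$ in \eqref{eq:E}, whose probability is bounded below. On $\mathcal E$, \eqref{eq:half} shows that $\alpha$ and $\beta$ tend to $\frac12$ in probability. By \eqref{eq:lin}, $\phi=x(\alpha-1)-(1-x)\beta$ then tends to $-\frac12$. But on $\mathcal E$ the value $u$ stays in a fixed compact subset of $(0,\infty)$. This contradicts \eqref{eq:half} with a larger $M$. Hence $F'>0$ on $(0,d)$. \qed

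\subsection{Proof of Part (b)}

Fix $0<t<d$. A non-trivial solution with $\eta=0$ exists by Lemma~\ref{lem:tight}. By \eqref{eq:zero}, every such solution has $\PP(u=0)=\PP(U=0)=q$.

\medskip\noindent
\emph{Step 1: Logarithmic moments.} Take a non-trivial solution, and realize it as $u=U/(t+UV)$. By \eqref{eq:dq}, there is $\varepsilon\in(0,1)$ with $\kappa:=d\,\PP(U\le\varepsilon)<1$. Let $\log^\pm$ be the positive and negative parts of $\log$, with the convention $\log^\pm0=0$. From $1/u=V+t/U$ we obtain
\begin{align*}
\log^+u&\le C+N+\one_{\{V\le\varepsilon\}}\sum_j\log^+u_j,\\
\log^-u&\le C+\log^+V+\sum_j\one_{\{U-u_j\le\varepsilon\}}\log^-u_j .
\end{align*}
The function $\min(\cdot,R)$ is subadditive on $[0,\infty)$. So the first line gives
\[
\E\min(\log^+u,R)\le C+d+\kappa\,\E\min(\log^+u,R).
\]
Letting $R\to\infty$ shows that $\E\log^+u<\infty$, and hence $\E\log^+V<\infty$. The same argument for the second line, with Mecke's formula, gives $\E\log^-u<\infty$. It follows that $\E\log^-V<\infty$ as well.

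\medskip\noindent
\emph{Step 2: Uniqueness.} Take two non-trivial solutions. Their couplings $(u,\tilde u)$ for which $u=0$ exactly when $\tilde u=0$ form a non-empty, convex, weakly compact set. Applying \eqref{eq:cav} to both coordinates, with common $N$ and $N'$, maps this set continuously into itself. By the Schauder--Tychonoff theorem, there is an invariant coupling. The inputs and the output then have the same joint law, so \ref{S1} and \ref{S2} hold for these pairs. We use tildes for quantities built from the second coordinate.

On $\{UV>0\}$, restrict $p$ and $\tilde p$ to the index $*$ and the indices $k$ with $v_k>0$. Both are then probability vectors with entries in $(0,1)$. Define
\[
\mathcal D:=\sum_e(p_e-\tilde p_e)\log\frac{p_e(1-p_e)}{\tilde p_e(1-\tilde p_e)}=\int_0^1Q\big(\tilde p+\tau(p-\tilde p),\,p-\tilde p\big)\dd\tau\ge0,
\]
and put $\mathcal D=0$ on $\{UV=0\}$. Substitute \eqref{eq:p}. The terms containing $\log(u/\tilde u)$ cancel because $\sum_e(p_e-\tilde p_e)=0$. This leaves
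\[
\mathcal D=\one_{\{UV>0\}}(x-\tilde x)\Big(\log\frac V{\tilde V}-\log\frac U{\tilde U}\Big)
+\sum_{k:\,v_k\hat v_k>0}(p_k-\tilde p_k)\Big(\log\frac{v_k}{\tilde v_k}-\log\frac{\hat v_k}{\tilde{\hat v}_k}\Big),
\]
where $\hat v_k=U/(t+U(V-v_k))$. Both terms are integrable by Step~1. The first is antisymmetric under \ref{S1}, and the second under \ref{S2}. Thus $\E\mathcal D=0$, and so $\mathcal D=0$ almost surely.

When $N=1$, $N'=2$ and all three inputs are positive, $p$ has three entries. By \eqref{eq:Q}, $\mathcal D=0$ then forces $p=\tilde p$. Comparing $p_1/p_*$ in the two vectors gives $u_1v_1=\tilde u_1\tilde v_1$. So two independent copies of $\log(u/\tilde u)$, conditioned on $u>0$, sum to zero. By \eqref{eq:iid}, $u=\tilde u$ almost surely.

\medskip\noindent
\emph{Step 3: The formula.} By Lemma~\ref{lem:tight} and uniqueness, the law of $u$ converges to the non-trivial solution as $\eta\to0$. The formula for $F$ follows from \eqref{eq:conv}. It gives $F(t)\ge\PP(UV=0)=1-(1-q)^2$, which is the lower bound on $a_d$. Finally, $a_d<1$ because $\rho_d>0$. \qed

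\subsection{Proof of Part (c)}

For $\eta>0$, put
\[
m=\E U,\qquad m_2=\E U^2,\qquad\nu=m+\|\dot U\|_2 .
\]
For fixed $t<d$, \eqref{eq:nontriv} and Jensen's inequality bound $m$ below uniformly in $\eta$. Along any sequence $t\uparrow d$, we may therefore choose $\eta\to0$ so quickly that
\[
\eta\le m^5\qquad\text{and}\qquad\dot F_\eta(t)-tF'(t)\to0 .
\]
By Lemmas~\ref{lem:mom} and~\ref{lem:tight}, $m\to0$ and $\E U^r=O(m^r)$ for each $r$. All derivatives below are taken at fixed $\eta$ and then evaluated along this sequence.

With $y=UV/t$, we have the exact expansions
\[
u=\frac Ut-\frac{U^2V}{t^2}+R_1,\qquad u^2=\frac{U^2}{t^2}-R_2,\qquad x=1-\frac{UV}t+R_3,
\]
where
\[
R_1=\frac Ut\,\frac{y^2}{1+y},\qquad R_2=\frac{U^2}{t^2}\,\frac{y(2+y)}{(1+y)^2},\qquad R_3=\frac{y^2}{1+y}.
\]
These remainders are $O(U^3V^2)$, $O(U^3V)$ and $O(U^2V^2)$, respectively. They also satisfy $|\dot R_i|\le CR_i(1+|\dot U|/U+|\dot V|/V)$. By the Cauchy--Schwarz inequality,
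\[
\E R_1=O(m^5),\qquad\E\dot R_1=O(m^4\nu),\qquad\E\dot R_2,\ \E\dot R_3=O(m^3\nu).
\]
The compound Poisson identities $m=\eta+d\,\E u$ and $m_2=m^2+d\,\E u^2$ become
\[
m_2=t-\frac{t^2}d+\frac{t^2}d\cdot\frac{\eta+d\,\E R_1}m,\qquad m^2=\Big(1-\frac d{t^2}\Big)m_2+d\,\E R_2 .
\]
Differentiate both identities, using $\dot t=t$ and $|\dot m|\le\nu$. The first gives $\dot m_2=-d+o(1)+O(m^3\nu)$. The second then gives
\begin{equation}\label{eq:mm}
2m\dot m=1-d+o(1)+O(m^3\nu).
\end{equation}

It remains to bound $\nu$. We have $\|\dot U\|_2^2=\dot m^2+d\,\|\dot u\|_2^2$ and
\[
|\dot u|=\frac{|t\dot U-tU-U^2\dot V|}{(t+UV)^2}\le\frac{|\dot U|+U}t+\frac{U^2|\dot V|}{t^2}.
\]
Since $U$ and $\dot V$ are independent, it follows that
\[
\|\dot U\|_2\le|\dot m|+\big(\sqrt d/t+O(m^2)\big)\|\dot U\|_2+O(m).
\]
As $\sqrt d/t\to d^{-1/2}<1$, we get $\nu\le C(|\dot m|+m)$. By \eqref{eq:mm}, $m\nu\le C+Cm^3\nu$, and so $m\nu=O(1)$. Hence $2m\dot m\to1-d$. Finally, $F_\eta=1-m^2/t+\E R_3$ gives
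\[
\dot F_\eta=-\frac{2m\dot m}t+O(m^2)\longrightarrow\frac{d-1}d .
\]
Therefore $\rho_d(\sqrt t)=F'(t)/\pi\to(d-1)/(\pi d^2)$. \qed

\begin{proof}[Proof of Corollary~\ref{cor}]
For $d>1$, apply Theorem~\ref{thm}(a). Let $d\le1$. Ordering the strongly connected components makes $A_n$ block triangular. So the number of non-zero eigenvalues is at most the number of vertices on directed cycles.

For any $L$, such a vertex either lies on a cycle of length at most $L$ or starts a self-avoiding directed path of length $L$. As $n\to\infty$, the first event has vanishing probability. The probability of the second tends to the probability that a Poisson$(d)$ branching process survives $L$ generations. This tends to $0$ as $L\to\infty$, and hence $\mu_d=\delta_0$.
\end{proof}

\section{Conclusions and Outlook}

We have shown that, for every $d>1$, the limiting spectrum of a directed Erd\H{o}s--R\'enyi graph keeps the qualitative form of the circular law apart from an atom at the origin. It fills a disc, has a smooth positive density, and ends in a jump. The main estimate, Proposition~\ref{prop:inv}, needs no density for the matrix entries or for the cavity variables. Splitting controls the very small and very large values of those variables, and independence of the subtrees controls the rest.

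We have not computed $a_d$ in closed form, described $\rho_d$ near the origin, or decided whether $\rho_d$ is real analytic. The radius $|z|=1$ is the natural place to look for a failure of analyticity, since long unbranched paths change there from amplifying the cavity variable to damping it. It would also be of interest to extend the argument to weighted entries and to directed graphs with prescribed degrees.

\end{document}
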